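# Spherical Fourier averages at the Lipschitz threshold, and Mattila's problem in dimensions three and four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E_\Omega(R)$ be the integral of $|\widehat{1_\Omega}(R\omega)|^2$ over the unit sphere of $\mathbb R^d$. We prove that its optimal decay exponent for $C^1$ domains is $d+\frac12$, and we find the exponent for all fractional Sobolev classes of $C^1$ domains. Just below Lipschitz regularity the exponent lies between $d+\frac1d$ and $d+\frac2d$, so it has a jump when $d\ge5$. The bound $E_\Omega(R)=O(R^{-d-1/2})$ fails for Lipschitz domains in every dimension $d\geq 3$. We also show that the Knapp example is not extremal in Mattila's problem on spherical averages of measures in $\mathbb R^3$.

## 1. Introduction

Write $e(t)=e^{2\pi it}$. For a finite measure $\mu$ on $\mathbb R^d$, put
$$\hat\mu(\xi)=\int e(-x\cdot\xi)\,d\mu(x),\qquad E_\mu(R)=\int_{S^{d-1}}|\hat\mu(R\omega)|^2\,d\omega .$$
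We write $E_\Omega$ when $d\mu=1_\Omega\,dx$. For a class $\mathcal C$ of boundaries, let $a_d(\mathcal C)$ be the supremum of the numbers $a$ such that $E_\Omega(R)=O_\Omega(R^{-a})$ for every bounded domain with boundary in $\mathcal C$. A $C^{0,s}$ boundary is locally the graph of an $s$-Hölder function.

### Previous results

Brandolini, Hofmann and Iosevich [BHI] proved the decay $R^{-d-1}$ for convex domains and for $C^{1,1/2}$ domains. Iosevich, Merlo and Mourgoglou [IMM] showed that $a_d(C^{1,s})=d+\min\{1,\frac12+2s\}$. For $d\ge3$, $0<s<1$ and $1\le p\le\infty$, they also proved
$$a_d(C^1\cap W^{1+s,p})\le d+\min\{1,\tfrac12+\gamma\},\qquad \gamma=s\min\{p,2\}.\tag{1}$$
They obtained equality when $sp\ge d-2$, or under a Dini condition on the normal.

For $C^1$ or rougher boundaries, the best available bound came from Mattila's problem. For a positive measure $\mu$ on the unit ball, let $c_\alpha(\mu)=\sup_{x,r}r^{-\alpha}\mu(B(x,r))$. The problem is to find the supremum $\beta_d(\alpha)$ of the numbers $\beta$ such that
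$$E_\mu(R)\lesssim c_\alpha(\mu)\,\|\mu\|\,R^{-\beta}\qquad\text{for all }\mu\text{ and all }R\ge1.$$
Mattila [M] and Wolff [W] solved it in the plane. By their work, [DGOWWZ] and Du–Zhang [DZ],
$$\beta_d(\alpha)\ge (d-1)\alpha/d\qquad(d/2\le\alpha\le d).\tag{2}$$
This gives the exponent $d+\frac1d$ for Lipschitz domains.

In the other direction, the Knapp example gives $\beta_d(\alpha)\le\min\{\alpha,\frac{\alpha+d-2}2\}$ for $d\geq 3$. Lucà–Rogers [LR] and Du [D] improved this for $d\ge4$ and $\alpha>d/2$. To my knowledge, no improvement was known for $d=3$, or for $d\geq 4$ and $\alpha\le d/2$.

### New results

**Theorem 1.** For every $d\ge2$,
$$a_d(C^1)=d+\tfrac12 .$$
For $d\ge3$, equality holds in (1) for all $0<s<1$ and $1\le p\le\infty$.

This determines the exponents left open in [IMM]. The picture changes abruptly below Lipschitz regularity.

**Theorem 2.** For every $d\geq 2$,
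$$d+\frac1d\ \le\ \lim_{s\uparrow1}a_d(C^{0,s})\ \le\ d+\frac2d .$$
More precisely, for every $\varepsilon>0$ there is a bounded domain with $E_\Omega(R)\ge R^{-d-2/d-\varepsilon}$ for arbitrarily large $R$. Its boundary is locally the graph of a function that lies in $W^{1,p}$ for all $p<\infty$ and has modulus of continuity $O(t\log^C(1/t))$, where $C=C(d,\varepsilon)$.

So the optimal exponent is continuous at regularity $1$ in the plane, and discontinuous there for $d\ge5$. The size of the jump tends to $\frac12$ as $d\to\infty$.

**Theorem 3.** Let $d\ge3$.

(a) There is a bounded Lipschitz domain such that, for some $c>0$ and arbitrarily large $R$,
$$E_\Omega(R)\ge R^{-d-1/2}\exp\Big(c\sqrt{\log R/\log\log R}\Big).$$

(b) Let $\Sigma=\{(\xi,1-|\xi|^2):|\xi|\le\frac12\}$. There is a bounded Lipschitz domain with $\int_\Sigma|\widehat{1_\Omega}(R\omega)|^2d\omega\ge R^{-d-3/8-o(1)}$ along a sequence $R\to\infty$.

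For $C^1$ domains, the average over $\Sigma$ is $O(R^{-d-1/2+\varepsilon})$; see the remark in Section 3.

**Theorem 4.** There is an absolute constant $c>0$ such that, for $d\in\{3,4\}$ and $2\le\alpha<d$,
$$\beta_d(\alpha)\le\frac{\alpha+d-2}{2}-c\,(d-\alpha).$$
In particular, $\beta_3(\alpha)<\frac{\alpha+1}2$ for $2\le\alpha<3$, and $\beta_4(2)<2$.

Thus Mattila's criterion $\alpha+\beta_d(\alpha)\ge d$ for the distance problem fails in a neighbourhood of $\alpha=2$ in $\mathbb R^4$.

Beyond standard facts, the proofs use three outside results: (1), (2), and the number fields from the disproof of the unit distance conjecture, stated in Section 7. I do not determine the exact exponent for Lipschitz domains when $d\ge3$. Nor do I prove that the suprema in Theorem 1 are always attained.

## 2. An oscillatory integral operator with a Lipschitz phase

We use the following consequence of multiplying by a cutoff and expanding in a Fourier series.

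**Separation of variables.** A function $\Psi(U,V)$ that is smooth on a fixed neighbourhood of a compact cube can be written on that cube as
$$\Psi(U,V)=\sum_\nu c_\nu\, e(k_\nu\cdot U)\,e(l_\nu\cdot V),\qquad |c_\nu|\le\kappa_\nu,\quad \sum_\nu\kappa_\nu<\infty .$$
The frequencies do not depend on $\Psi$, and the $\kappa_\nu$ depend on $\Psi$ only through bounds for its derivatives.

Let $X,Y:[0,1]^m\to\mathbb R^d$ be Lipschitz. Let $\Phi$ be a real smooth function on $\mathbb R^d\times\mathbb R^d$ whose derivatives of each order at least $2$ are bounded. Constants in this section may depend on $m$, $d$, these bounds, and the Lipschitz constants. Put $\phi(x,y)=\Phi(X(x),Y(y))$ and
$$\Delta(x,x';y,y')=\phi(x,y)-\phi(x,y')-\phi(x',y)+\phi(x',y').$$

**Proposition 5.** For every $\eta>0$ there is $\epsilon>0$ with the following property. Suppose that, for all $x,x',y,y'$,
$$|\Delta(x,x';y,y')+(x-x')\cdot(y-y')|\le\epsilon|x-x'||y-y'| .\tag{3}$$
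Then, for $\lambda\ge1$, the operator $\mathcal Tf(x)=\int e(\lambda\phi(x,y))f(y)\,dy$ has norm $O_\eta(\lambda^{-m/2+\eta})$ on $L^2([0,1]^m)$.

The proof is an induction on scales in the spirit of the butterfly algorithm [CDY]. It never differentiates $X$ or $Y$.

*Proof.* Let $K$ be a large power of $2$, and take $\epsilon=K^{-1-m/2}$. Let $N(r)$ be the largest norm of $f\mapsto \mathcal T(1_Jf)$ over dyadic cubes $J$ of side $r$. We claim that
$$N(Kr)\le C_0N(r)\qquad(\lambda^{-1}\le r\le K^{-1}),\tag{4}$$
with $C_0$ independent of $K$. Granting this, choose $K$ with $C_0\le K^\eta$, and $n$ with $K^n\le\lambda<K^{n+1}$. The trivial bound $N(r)\le r^{m/2}$ then gives
$$N(1)\le C_0^nK^{-nm/2}\lesssim_\eta\lambda^{-m/2+\eta}.$$

To prove (4), let $f$ be supported in a dyadic cube of side $Kr$ and centre $y_0$. Split that cube into $K^m$ cubes $J$ of side $r$, with centres $y_J$. Split the $x$-cube into dyadic cubes $I$ of side $\ell$, where $\frac12<\lambda\ell r\le1$. Fix $I$ and a point $z\in I$, and set
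$$\chi_J(x)=e\big(\lambda\phi(x,y_J)-\lambda\phi(z,y_J)\big).$$

By (3), for $x\in I$ and up to a unimodular factor independent of $J$,
$$\chi_J(x)=e\big(-\lambda(x-z)\cdot(y_J-y_0)\big)+O(\epsilon K).$$
These exponentials are orthogonal on a cube of side $1/(\lambda r)<2\ell$ containing $I$. By the choice of $\epsilon$, we also have $\epsilon K\sum|a_J|\le(\sum|a_J|^2)^{1/2}$. Hence
$$\Big\|\sum_Ja_J\chi_J\Big\|_{L^2(I)}^2\le C|I|\sum_J|a_J|^2.\tag{5}$$

For $x\in I$ and $y\in J$,
$$e(\lambda\phi(x,y))=\chi_J(x)\,e(\lambda\phi(z,y))\,e\big(\lambda\Delta(x,z;y,y_J)\big).$$
The vectors $U=(X(x)-X(z))/\ell$ and $V=V_J(y)=(Y(y)-Y(y_J))/r$ are bounded, and
$$\lambda\Delta(x,z;y,y_J)=\lambda\ell r\int_0^1\!\!\int_0^1\partial_X\partial_Y\Phi\big(X(z)+s\ell U,\,Y(y_J)+trV\big)[U,V]\,ds\,dt .$$
This is a smooth function of $(U,V)$, with derivative bounds independent of $K,\lambda,r,z,J$. Separate variables in $e(\lambda\Delta)$, and put $f_{J,\nu}(y)=1_J(y)\,e(l_\nu\cdot V_J(y))f(y)$. For $x\in I$ we obtain
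$$\mathcal Tf(x)=\sum_\nu e(k_\nu\cdot U)\sum_Jc_\nu^{z,J}\,\chi_J(x)\,\mathcal Tf_{J,\nu}(z),\qquad|c_\nu^{z,J}|\le\kappa_\nu .$$
By (5) and Cauchy–Schwarz in $\nu$,
$$\|\mathcal Tf\|_{L^2(I)}^2\le C|I|\sum_\nu\kappa_\nu\sum_J|\mathcal Tf_{J,\nu}(z)|^2 .$$
The functions $f_{J,\nu}$ depend on neither $I$ nor $z$. Averaging over $z\in I$ and summing over $I$ gives
$$\|\mathcal Tf\|_2^2\le C\sum_\nu\kappa_\nu\sum_J\|\mathcal Tf_{J,\nu}\|_2^2\le C_0^2N(r)^2\|f\|_2^2 .$$
This is (4). ∎

## 3. Proof of Theorem 1

**Theorem 6.** Let $1\le k\le d-1$ and $0<\eta<\frac12$. There is $L=L(d,\eta)>0$ with the following property. Let $F:\mathbb R^k\to\mathbb R^{d-k}$ be $L$-Lipschitz, let $X(u)=(u,F(u))$, and let $b\in L^2(\mathbb R^k)$ be supported in the unit ball. Then, for $R\geq 1$,
$$\int_{S^{d-1}}\Big|\int e(-R\omega\cdot X(u))\,b(u)\,du\Big|^2d\omega\lesssim_{d,\eta} R^{-k}\big(1+R^{\frac{k-d+2}2+\eta}\big)\|b\|_2^2 .$$

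Up to the factor $R^\eta$, this is the dual Euclidean form of the restriction estimate of Burq, Gérard and Tzvetkov [BGT] for smooth submanifolds. For hypersurfaces with Dini normal it is proved in [IMM] with $\eta=0$.

*Proof.* Let $\sigma$ be surface measure on the sphere. The left side equals
$$\iint\hat\sigma\big(R(X(u)-X(v))\big)\,b(u)\overline{b(v)}\,du\,dv .$$
For $|w|\ge1$ we have $\hat\sigma(w)=\sum_\pm e(\pm|w|)a_\pm(w)$, with $|\partial^\alpha a_\pm(w)|\lesssim_\alpha|w|^{-(d-1)/2-|\alpha|}$.

Let $D$ be a large constant. Take a Whitney decomposition of $\{u\ne v\}$ into products $Q\times Q'$ of dyadic cubes of equal side $\rho$, whose centres $c,c'$ are at distance $r\in[D\rho,3D\rho]$. Each cube occurs in $O_D(1)$ products. Put
$$\ell=\sqrt k\,\rho,\qquad\delta=\ell/r,\qquad\lambda=Rr\delta^2 .$$
The products with $\lambda<1$ lie in $\{|u-v|\lesssim_D1/R\}$. By Schur's test they contribute $O_D(R^{-k}\|b\|_2^2)$ in total.

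Fix a product with $\lambda\ge1$, and rotate $\mathbb R^k$ so that $c-c'=re_1$. Points of $Q$ and $Q'$ can be written as $u=c+\ell(t,x)$ and $v=c'+\ell(s,y)$, where $(t,x)$ and $(s,y)$ lie in $[-\frac12,\frac12]\times[-\frac12,\frac12]^{k-1}$. Define
$$X_t(x)=\frac{X(u)-X(c)}\ell,\qquad Y_s(y)=\frac{X(v)-X(c')}\ell,\qquad w=\frac{X(c)-X(c')}r=e_1+O(L).$$
Then $R|X(u)-X(v)|=\lambda\,\Phi(X_t(x),Y_s(y))$, where
$$\Phi(Z,Z')=\delta^{-2}|w+\delta(Z-Z')| .$$
On a fixed ball containing the relevant points, the derivatives of $\Phi$ of each order at least $2$ are bounded uniformly for large $D$. We modify $\Phi$ outside that ball so that this holds everywhere.

On the ball, the mixed Hessian of $\Phi$ is $-(\mathrm{Id}-e_1\otimes e_1)+O(L+\delta)$. Also
$$X_t(x)-X_t(x')=(0,x-x',0)+O(L|x-x'|),$$
and likewise for $Y_s$. Thus (3) holds with $\epsilon=O(L+1/D)$. Fix $D$ large and $L$ small so that Proposition 5 applies, with $m=k-1$, for every $t$ and $s$. When $k=1$ its conclusion is trivial.

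The amplitudes are $(Rr)^{-(d-1)/2}$ times uniformly smooth functions of $(X_t(x),Y_s(y))$. Separation of variables absorbs these smooth functions into $b$. The two signs of the phase are related by complex conjugation. Apply Proposition 5 for fixed $t,s$, and then Cauchy–Schwarz in $t,s$. The contribution of $Q\times Q'$ is at most a constant times
$$\rho^k(R\rho)^{-\frac{d-1}2-\frac{k-1}2+\eta}\|b\|_{L^2(Q)}\|b\|_{L^2(Q')}=R^{-k}(R\rho)^{\frac{k-d+2}2+\eta}\|b\|_{L^2(Q)}\|b\|_{L^2(Q')} .$$
Sum over the products of side $\rho$, and then over dyadic $\rho$ with $1\lesssim R\rho\lesssim R$. ∎

*Proof of Theorem 1.* The upper bounds for $a_d$ are (1) and $a_d(C^1)\le\inf_{s>0}a_d(C^{1,s})=d+\frac12$.

For the lower bounds, fix $\eta$ and cover $\partial\Omega$ by finitely many graphs $X(u)=(u,F(u))$ with a sufficiently small Lipschitz constant $L$. By the divergence theorem and a partition of unity, $E_\Omega(R)$ is bounded by a constant times a finite sum of terms $R^{-2}\int|I(\omega)|^2d\omega$, where
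$$I(\omega)=\int e(-R\omega\cdot X(u))\,g(u)\,du .$$
Here $g$ is a compactly supported Lipschitz cutoff multiplied by $1$ or by a partial derivative of $F$. Theorem 6 with $k=d-1$ gives $E_\Omega(R)\lesssim R^{-d-1/2+\eta}$. This proves the first assertion.

Now suppose that $\nabla F\in W^{s,p}$. We take one finite difference, as in [BHI, IMM]. Since $g\in W^{s,p}\cap L^\infty$ has compact support,
$$\|g(\cdot+h)-g\|_2^2\lesssim|h|^\gamma .$$
This follows from $\|g(\cdot+h)-g\|_p\lesssim|h|^s$, using boundedness if $p\le2$ and Hölder's inequality if $p\ge2$. The same estimate holds for $\nabla F$ near the support of $g$.

Write $\omega=(\omega',\omega_d)$. Let $\chi\ge0$ be a smooth cutoff on the sphere, equal to $1$ for $|\omega'|\le\frac12$ and supported in $|\omega'|\le\frac34$. Every chord $X(u)-X(v)$ makes a definite angle with $\pm\omega$ for $\omega\in\operatorname{supp}\chi$. Integration by parts on the sphere gives
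$$\big|\widehat{\chi\sigma}\big(R(X(u)-X(v))\big)\big|\lesssim(1+R|u-v|)^{-d}.$$
Hence $\int\chi|I|^2d\omega\lesssim R^{1-d}$.

Cover the remaining directions by finitely many caps $V$, on each of which $|\omega_j|\ge c_d>0$ for some $j<d$. We may assume $L\le c_d/2$. Put $h=e_j/(4R)$ and
$$H(u)=4R\big(F(u+h)-F(u)\big),\qquad m(u,\omega)=e\Big(-\frac{\omega_j+\omega_dH(u)}4\Big),\qquad G=\frac g{1-m}.$$
On $V$ we have $|1-m|\gtrsim1$. Since $e(-R\omega\cdot X(u+h))=m(u,\omega)\,e(-R\omega\cdot X(u))$, translating the variable of integration gives
$$I(\omega)=\int e(-R\omega\cdot X(u))\,B(u,\omega)\,du,\qquad B(u,\omega)=m(u,\omega)\big(G(u+h,\omega)-G(u,\omega)\big).$$
The function $B$ and each of its $\omega$-derivatives are bounded by a constant times
$$|g(u+h)-g(u)|+|g(u)||H(u+h)-H(u)| .$$
Since $H$ is an average of translates of $\partial_jF$, the squared $L^2$ norm of this majorant is $O(R^{-\gamma})$. Sobolev embedding in the second variable of $B$ gives, for $\omega\in V$,
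$$|I(\omega)|^2\lesssim\sum_{|\alpha|\le d}\int_V\Big|\int e(-R\omega\cdot X(u))\,\partial_\theta^\alpha B(u,\theta)\,du\Big|^2d\theta .$$
Integrate in $\omega$ and apply Theorem 6 for each $\theta$. Altogether,
$$E_\Omega(R)\lesssim R^{-d-1}+R^{-d-1/2-\gamma+\eta}.\qquad∎$$

**Remark.** Theorem 6 holds for any smooth compact convex hypersurface of positive curvature in place of the sphere. The phase $|w|$ is replaced by the support function at $\pm w$. Its Hessian is positive definite on $w^\perp$, so (3) holds after a linear change of $y$, and the rest of the proof is unchanged. The cap $\Sigma$ lies in such a hypersurface and avoids the origin. So the $C^1$ bound $O(R^{-d-1/2+\varepsilon})$ also holds for averages over $\Sigma$.

## 4. From point sets to domains

Let $\|t\|_{\mathbb T}$ be the distance from $t$ to $\mathbb Z$, and let $\pi_v$ be the orthogonal projection onto $v^\perp$. For $R,L\ge1$, an **$(R,L)$-configuration** consists of a finite set $P\subset\overline B(0,R)$ and a measurable set $\Theta\subset S^{d-1}$ such that:

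- **(C1)** $\|p\cdot\omega\|_{\mathbb T}\le\frac1{10}$ for all $p\in P$ and $\omega\in\Theta$.
- **(C2)** There is $v\ne0$ with $|\pi_v(p-p')|\ge L^{-1}\max\{1,|p-p'|\}$ for all distinct $p,p'\in P$.

Its **size** is $S=(LR)^{-2d}(\#P)^2|\Theta|$.

**Proposition 7.** Suppose we are given $(R_j,L_j)$-configurations of sizes $S_j$, and numbers $0<\rho_j\le100^{-j}$, for $j\geq 1$. Then there is a bounded domain $\Omega$ with
$$E_\Omega(R_j/\rho_j)\gtrsim_d\rho_j^{2d}S_j\qquad\text{for infinitely many }j .$$
It is obtained from a smooth domain by replacing a flat piece of the boundary with the graph of $F=\sum_jF_j$. The $F_j$ are $2L_j$-Lipschitz, bounded by $2\rho_j$, and supported in disjoint balls of radii $2\rho_j$. In particular,
$$|F(u)-F(u')|\le8\sup_j\min\{L_j|u-u'|,\rho_j\}.\tag{6}$$
The same holds with $\Sigma$ in place of the sphere, provided that $v$ does not depend on $j$.

*Proof.* Consider one configuration. Use orthonormal coordinates $(u,z)$ in which $v$ is vertical. By (C2), the set $P/R$ lies on the graph of an $L$-Lipschitz function $f$. By Lipschitz extension, we may take $f$ defined on $\mathbb R^{d-1}$, with $|f|\le1$ and $f=0$ for $|u|\ge2$. Put
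$$h(u)=\Big(\frac1{100R}-L\operatorname{dist}(u,\pi_vP/R)\Big)_+,\qquad W=\{(u,z):f(u)\le z<f(u)+h(u)\}.$$
By (C2), $h$ is a sum of $\#P$ cones with disjoint bases. Hence $|W|\gtrsim(LR)^{-d}\#P$. Every point of $W$ is within $3/(100R)$ of $P/R$. By (C1), $\operatorname{Re}e(-R\omega\cdot x)\ge\frac12$ for $x\in W$ and $\omega\in\Theta$. Therefore
$$E_W(R)\ge\tfrac14|W|^2|\Theta|\gtrsim S .$$

Carry this out for every $j$, obtaining $f_j,h_j,W_j$. For the sphere, first rotate the configurations so that they have the same vertical direction. Let $\epsilon_j\in\{0,1\}$ be independent fair bits, and set
$$F_j(u)=\rho_j\,(f_j+\epsilon_jh_j)\big((u-2^{-j}e_1)/\rho_j\big).$$
Take a smooth bounded convex domain that agrees with $\{z<0\}$ in $B(0,2)$. Define $\Omega$ by replacing it in that ball with $\{z<F(u)\}$.

Changing $\epsilon_j$ from $0$ to $1$ adds a translate of $\rho_jW_j$ to $\Omega$. By the triangle inequality, whatever the other bits are, at least one value of $\epsilon_j$ gives
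$$E_\Omega(R_j/\rho_j)\ge\tfrac14\rho_j^{2d}E_{W_j}(R_j).$$
Each of these events has probability at least $\frac12$. By Fatou's lemma, with probability at least $\frac12$ infinitely many of them occur. ∎

## 5. Proof of Theorem 2

**The decay estimate.** Fix a real $\psi\in C_c^\infty(B(0,1))$ with $\int\psi=0$ and $|\hat\psi|\ge1$ on the unit sphere. Let $\Omega$ be a $C^{0,s}$ domain, and let $f=1_\Omega*R^d\psi(R\,\cdot)$. Then $f$ is bounded and is supported within $1/R$ of $\partial\Omega$. In each graph chart, this neighbourhood has vertical thickness $O(R^{-s})$. So
$$\int_{B(x,r)}|f|\lesssim R^{-s}r^{d-1}\qquad\text{for all }x\text{ and }r .$$
Apply (2), with $\alpha=d-1$, to the positive and negative parts of $f$. This gives
$$E_\Omega(R)\le E_{f\,dx}(R)\lesssim R^{-2s-(d-1)^2/d+\varepsilon}.$$
Hence $a_d(C^{0,s})\ge d+\frac1d-2(1-s)$.

**The example.** We reach the exponent of the lattice example in [LR] with a set defined by digits. Unlike a lattice, this set lies on a graph with a polylogarithmic Lipschitz constant. Almost regular sets also provide counterexamples in projection theory [OR].

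Fix a large integer $K$. For $n\ge2$, put
$$A=n^K,\qquad B=A^{d-1},\qquad T=100\,d\,nA^d,\qquad R=T^n .$$
Consider the vectors
$$\xi=\sum_{k=0}^{n-1}a_kT^{-k},\quad a_k\in\{1,\dots,A\}^d,\qquad\qquad x=\sum_{j=0}^{n-1}b_jT^j,\quad b_j\in\{0,\dots,B-1\}^d .$$
Different digit sequences give different vectors. In $x\cdot\xi$, the terms with $j\ge k$ are integers. Therefore
$$\|x\cdot\xi\|_{\mathbb T}\le ndAB\sum_{l\ge1}T^{-l}\le\tfrac1{50}.\tag{7}$$

*Many frequencies near one sphere.* We have $|\xi|^2=\sum_{l=0}^{2n-2}c_lT^{-l}$, where $c_l=\sum_{j+k=l}a_j\cdot a_k$ is an integer in $[1,ndA^2]$. By pigeonholing, there is a set $\Lambda$ of vectors $\xi$ on which $c_0,\dots,c_n$ are constant, with
$$\#\Lambda\ge A^{dn}(ndA^2)^{-n-1}.$$
Let $r\in[1,2\sqrt d\,A]$ be the length of one element of $\Lambda$. For every $\xi\in\Lambda$,
$$\big||\xi|-r\big|\le\big||\xi|^2-r^2\big|\le2ndA^2T^{-n-1}\le\frac1{50R}.$$
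Let $\Theta$ consist of the unit vectors within $1/R$ of $\Lambda/r$. The points of $\Lambda/r$ are separated by at least $T^{1-n}/r>2/R$. Hence $|\Theta|\gtrsim R^{1-d}\,\#\Lambda$.

Let $P$ be the set of all vectors $rx$. Then $\#P=B^{dn}$, and $|p|\le4dABT^{n-1}\le R/50$ for $p\in P$. Together with (7), this gives (C1).

*The graph property.* Let $v=(A^{-1},\dots,A^{-(d-1)},1)$. Define the linear map
$$\mathcal L(b)=\big(b^{(i)}-A^{-i}b^{(d)}\big)_{1\le i<d},$$
where superscripts denote coordinates. It kills $v$, so $|\mathcal L(b)|_\infty\le2|\pi_vb|$.

Let $b\in\mathbb Z^d$ be nonzero, with $|b|_\infty<B$. We claim that $|\mathcal L(b)|_\infty\ge1/A$. This is clear if $b^{(d)}=0$. Otherwise $0<|b^{(d)}|<A^{d-1}$, so there is $i\in[1,d-1]$ such that $A^{i-1}$ divides $b^{(d)}$ and $A^i$ does not. The $i$-th coordinate of $\mathcal L(b)$ then lies in $A^{-1}\mathbb Z\setminus\mathbb Z$. This proves the claim.

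If $j$ is the highest position at which the digits of $x$ and $x'$ differ, it follows that
$$|\mathcal L(x-x')|_\infty\ge\frac{T^j}A-4BT^{j-1}\ge\frac{T^j}{2A},\qquad 1\le|x-x'|\le2\sqrt d\,BT^j .$$
Thus (C2) holds with $L=T$.

*The size.* As $n\to\infty$,
$$A^n=R^{\frac K{Kd+1}+o(1)},\qquad n^n=R^{\frac1{Kd+1}+o(1)},\qquad T=R^{o(1)} .$$
Hence $S\ge R^{\tau_K-o(1)}$, where
$$\tau_K=1-3d+\frac{K\big(2d(d-1)+d-2\big)-1}{Kd+1}\ \longrightarrow\ -d-\frac2d\qquad(K\to\infty).$$

Fix $K$ with $\tau_K>-d-\frac2d-\varepsilon$. Apply Proposition 7 along a rapidly increasing sequence of values of $n$, with $\rho_j=R_j^{-\varepsilon}$. We obtain
$$E_\Omega(R')\ge (R')^{-d-2/d-(2d+1)\varepsilon}$$
for infinitely many of the radii $R'=R_j/\rho_j$.

Since $n\le\log R$, we have $L_j\lesssim\log^{Kd+1}(1/\rho_j)$. So (6) gives the modulus of continuity $O(t\log^{Kd+1}(1/t))$. Also $\sum_jL_j^p\rho_j^{d-1}<\infty$, so $F\in W^{1,p}$ for every $p<\infty$. The domain is $C^{0,s}$ for every $s<1$, and $\varepsilon$ is arbitrary. ∎

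## 6. Proof of Theorem 3

Both examples combine one Knapp direction with an arithmetic set in a plane, following Bourgain [B] and Du [D]. The new point is that, at each scale, the arithmetic set extends in only one direction. This allows a Lipschitz graph to pass through all of it.

### Part (a)

*Frequencies.* Let $m$ be even, and put $T=100\,(m+1)!$. For each $\epsilon\in\{\pm1\}^m$, consider the Gaussian integer
$$\zeta_\epsilon=\prod_{j=1}^m(T+i\epsilon_jj)=\sum_{k=0}^m i^k\sigma_kT^{m-k}.$$
Products of this kind are used in [CG] to find close lattice points on circles. The $\sigma_k$ are integers, with $\sum_k|\sigma_k|\le(m+1)!=T/100$.

All the $\zeta_\epsilon$ have the same modulus $q\in[T^m,1.01\,T^m]$. They are distinct: the bound on the $\sigma_k$ shows that $\zeta_\epsilon$ determines the $\sigma_k$, and these determine the numbers $\epsilon_jj$.

*Points.* Let $\mathcal W\subset\mathbb C$ consist of the numbers
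$$w=g+\sum_{j=1}^ma_j(iT)^{-j},\qquad g\in\mathbb Z[i],\quad |g|\le q,\quad a_j\in\{0,1,\dots,0.9T-1\}.$$
Then $\bar w\zeta_\epsilon$ is the Gaussian integer $\bar g\zeta_\epsilon$ plus the sum of the terms $a_j\sigma_k\,i^{j+k}T^{m-j-k}$.

- The terms with $j+k\le m$ are Gaussian integers.
- The terms with $j+k=m+1$ are purely imaginary, because $m$ is even.
- The remaining terms have total modulus at most $\sum_k|\sigma_k|/T\le\frac1{100}$.

Therefore
$$\|\operatorname{Re}(\bar w\zeta_\epsilon)\|_{\mathbb T}\le\tfrac1{100}.\tag{8}$$

Identify $\mathbb R^d$ with $\mathbb R\times\mathbb C\times\mathbb R^{d-3}$. Put $R=dq^2$ and
$$P=\big(\mathbb Z\cap[0,q/100]\big)\times q\mathcal W\times\big(\mathbb Z\cap[0,q^2]\big)^{d-3}\subset\overline B(0,R).$$
Let $\Theta$ consist of the unit vectors $(\omega_1,\tilde\omega)$ such that, for some $\epsilon$,
$$|\omega_1|\le(400R)^{-1/2},\qquad|\tilde\omega-(\zeta_\epsilon/q,0)|\le\frac1{100R}.$$
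Condition (C1) follows from (8). The $2^m$ pieces of $\Theta$ are disjoint. Since $1-\sqrt{1-\omega_1^2}\le1/(400R)$, each piece has measure $\gtrsim R^{-1/2}R^{-(d-2)}$.

*The graph property.* Let $(s,z,y)$ be the difference of two points of $P$. We claim that
$$|z|\le40\,|z-(1+i)s| .\tag{9}$$
If the two values of $g$ differ, then $|z|\ge q/10\ge10|s|$, and (9) follows.

If the values of $g$ agree but some digits differ, let $j$ be the first such index, and let $b\ne0$ be the difference of those digits. Then
$$z=q(iT)^{-j}(b+\theta),\qquad|\theta|\le0.9,\quad|\operatorname{Re}\theta|\le0.01 .$$
In particular $|z|\ge\frac12$. Moreover,
$$|\operatorname{Re}(b+\theta)|-|\operatorname{Im}(b+\theta)|\ge0.09|b|\ge|b+\theta|/25 .$$
Multiplication by a power of $i$ only permutes the coordinate axes. Hence $|\operatorname{Re}z-\operatorname{Im}z|\ge|z|/25$, which gives (9). In the remaining case $z=0$, and (9) is trivial.

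The linear map $(s,z,y)\mapsto(z-(1+i)s,\,y)$ kills $v=(1,1+i,0)$. By (9), $|p-p'|\lesssim|\pi_v(p-p')|$ for $p,p'\in P$. We have also shown that different parameters give points at distance at least $\frac12$. Thus (C2) holds with $L$ independent of $m$.

*The size.* We have
$$\#P\gtrsim q\cdot q^2(0.9T)^m\cdot q^{2(d-3)}\gtrsim0.9^mR^{d-1}.$$
Consequently,
$$S\gtrsim(2\cdot0.9^2)^mR^{-d-1/2}=1.62^mR^{-d-1/2}.$$
Apply Proposition 7 with $m_j=2j^2$ and $\rho_j=100^{-j}$. By (6), the domain is Lipschitz. For infinitely many $j$, the radius $R'=R_j/\rho_j$ satisfies
$$E_\Omega(R')\ge1.5^{m_j}(R')^{-d-1/2}.$$
Since $m_j\le\log R'\lesssim m_j^2\log m_j$, we have $m_j\gtrsim\sqrt{\log R'/\log\log R'}$. This proves (a).

### Part (b)

Let $N$ be a large integer, and put $R=dN^8$. Let $P$ consist of the integer points $(s,x,y,t)\in[0,N^8]^d$, with $y\in\mathbb Z^{d-3}$, such that
$$s\le N^4/100,\qquad x\in N^2\mathbb Z,\qquad t\in N^4\mathbb Z+[0,N^2/100].$$
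Then $\#P\gtrsim R^{d-1}$.

Let $c=c(d)$ be small. Let $\Theta$ consist of the points $\omega=(\xi,1-|\xi|^2)\in\Sigma$ such that, for some integer $1\le j\le N$,
$$|\xi_1|\le cN^{-4},\qquad|\xi_2-j/N^2|\le cN^{-8},\qquad|\xi_i|\le cN^{-8}\quad(i\ge3).$$
Then $|\Theta|\gtrsim NR^{-d+3/2}$. For $p\in P$ and $\omega\in\Theta$,
$$p\cdot\omega=xj/N^2+t-tj^2/N^4+O(c),$$
so (C1) holds.

Let $(s,x,y,t)$ now be the difference of two points of $P$. If $|t|\ge N^4/2$, then $|s-t|\ge|t|/2$. Otherwise $|t|\le N^2/100$, and then $|x-t|\ge|t|$. In both cases,
$$|t|\le2\big(|s-t|+|x-t|\big).$$
So (C2) holds with $v=(1,1,0,1)$ and $L=O(1)$.

The size is $\gtrsim R^{-d-3/8}$. Apply Proposition 7 with $N_j=2^{j^2}$ and $\rho_j=100^{-j}$, discarding finitely many $j$. ∎

## 7. Proof of Theorem 4

We use the arithmetic input of OpenAI's disproof of the unit distance conjecture, as presented in [ABG+, Lemma 2.2 and the proof of Theorem 1.1].

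> There are an integer $D\geq 1$ and CM fields $\mathbb K$ of arbitrarily large degree $2n$ such that $D^{-1}\mathcal O_{\mathbb K}$ contains a set $U$ of at least $2^n$ elements having modulus $1$ in every complex embedding.

The positive definite weight below follows Cairo [C]. Number fields of large degree were applied to the Mizohata–Takeuchi problem in [CFKOZZ].

*A planar set.* Embed $\Lambda=D^{-1}\mathcal O_{\mathbb K}$ as a lattice in $\mathbb C^n$. Let $\mathbb D_t$ be the closed polydisc of radius $t$. By averaging over translates, there is $a$ such that $G=(a+\Lambda)\cap\mathbb D_{10}$ is nonempty and $\#(G\cap\mathbb D_9)\ge0.81^n\#G$. Then
$$\#\big(G\cap(G+u)\big)\ge0.81^n\,\#G\qquad(u\in U).$$
A nonzero algebraic integer has norm of modulus at least $1$. So every nonzero difference of points of $G$ has first coordinate of modulus at least $(20D)^{-n}$.

Project $G$ and $U$ to the first coordinate, identify $\mathbb C$ with $\mathbb R^2$, and put $M=(20D)^{3n}$. For large $n$, the set $G$ is $M^{-1}$-separated and $\#G\le M$. The set $U$ lies on the unit circle. Define
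$$w(y)=\frac1{\#G}\Big|\sum_{\xi\in G}e(\xi\cdot y)\Big|^2=\sum_\theta w_\theta\,e(\theta\cdot y),\qquad w_\theta=\frac{\#(G\cap(G+\theta))}{\#G}\ge0 .$$
For an absolute constant $\delta>0$,
$$\sum_{u\in U}w_u^2\ge(2\cdot0.81^2)^n\ge M^\delta .\tag{10}$$
Moreover,
$$0\le w\le M,\qquad\int_{B(y,r)}w\lesssim r^2\quad\text{for }r\ge M.\tag{11}$$
For the second bound, majorize the indicator of the disc by a nonnegative function of integral $O(r^2)$ whose Fourier transform is supported in $B(0,1/(2r))$. By separation, only $\theta=0$ contributes.

*The measure.* Let $k=d-2$, and define $R$ by $R^{1/2}=M^{1+1/(d-\alpha)}$. Take nonnegative smooth functions $\varphi_1$ on $\mathbb R^k$ and $\varphi_2$ on $\mathbb R^2$, each supported in $B(0,\frac1{20})$, with integral $1$ and nonnegative Fourier transform. Their Fourier transforms are at least $\frac12$ on the unit ball. Let $\mu=\mu_1\otimes\mu_2$, where
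$$d\mu_1=R^{k/2}\varphi_1(R^{1/2}x)\,dx,\qquad d\mu_2=\varphi_2(y)\,w(Ry)\,dy .$$

By (11), $\|\mu\|\lesssim1$. A ball of radius $r\ge M/R$ has measure
$$\lesssim\min\{1,R^{1/2}r\}^k\,r^2\le R^{(\alpha-2)/2}r^\alpha .$$
A ball of radius $r\le M/R$ has measure
$$\lesssim M(R^{1/2}r)^kr^2\le M(MR^{-1/2})^{d-\alpha}R^{(\alpha-2)/2}r^\alpha=R^{(\alpha-2)/2}r^\alpha .$$
Thus $c_\alpha(\mu)\|\mu\|\lesssim R^{(\alpha-2)/2}$.

For $\omega=(\omega',\omega'')\in\mathbb R^k\times\mathbb R^2$,
$$\hat\mu(R\omega)=\hat\varphi_1(R^{1/2}\omega')\sum_\theta w_\theta\,\hat\varphi_2\big(R(\omega''-\theta)\big),$$
and all the terms are nonnegative. For each $u\in U$, the unit vectors with $|\omega'|\le\frac12R^{-1/2}$ and $|\omega''-u|\le1/R$ form a set of measure $\gtrsim R^{-k/2-1}$. By (10),
$$E_\mu(R)\gtrsim M^\delta R^{-d/2}.\tag{12}$$
Letting $n\to\infty$, we conclude that
$$\beta_d(\alpha)\le\frac{\alpha+d-2}2-\frac{\delta\,(d-\alpha)}{2(d-\alpha+1)} .$$
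This proves the theorem with $c=\delta/6$. ∎

The same measure shows that Theorem 6 needs a small Lipschitz constant.

**Corollary 8.** For $d=4$, $k=2$ and $\eta<\delta/3$, the estimate of Theorem 6 does not hold uniformly over $2$-Lipschitz graphs, even when $|b|\le1$ and $\|b\|_2$ is replaced by $1$.

*Proof.* Take $d=4$ and $\alpha=2$ above, so that $R=M^3$. Tile the $y$-plane by squares $Q$ of side $h=R^{-1/2}$. By (11), $\mu_2(Q)\lesssim h^2$. In each square of positive measure, choose a random point $y_Q$ with law $\mu_2|_Q/\mu_2(Q)$. The measure
$$\mu'=\mu_1\otimes\sum_Q\mu_2(Q)\,\delta_{y_Q}$$
has expectation $\mu$. By Jensen's inequality, some realization satisfies $E_{\mu'}(R)\ge E_\mu(R)$.

Split the squares into four classes according to the parities of their coordinates. The part $\mu''$ of $\mu'$ coming from one of these classes satisfies, by (12),
$$E_{\mu''}(R)\ge\tfrac1{16}E_\mu(R)\gtrsim R^{-2+\delta/3}.$$
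Any difference $(x,y)$ of points of its support has $|x|\le h/10$, and either $y=0$ or $|y|\ge h$. Hence $|x-y|\le2|x+y|$. By Kirszbraun's theorem, the support lies on a $2$-Lipschitz graph over the plane $\{x=y\}$. The projection of $\mu''$ to that plane has density $O(Rh^2)=O(1)$. ∎
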